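\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\blacksquare$\bigskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\miss}{\mathrm{miss}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title{Approximation Thresholds for Independent Sets\\ in Degenerate and Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The approximability of maximum independent set (MIS) in graphs of average degree $d$, and of maximum weight independent set (MWIS) in $d$-degenerate graphs, was known to lie between $d/\log^2 d$ and $d\log\log d/\log d$. We determine both up to a constant factor. For average degree $d$ the threshold is $\Theta(d/\log^{3/2}d)$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. For weighted $d$-degenerate graphs it is $\Theta(d/\log d)$, where the lower bound assumes the Small Set Expansion Hypothesis. For unweighted $d$-degenerate graphs it is $\Theta(d/\log^2 d)$. Thus weights make the problem harder by an unbounded factor, a conclusion that we also derive from the hardness of unique games alone. Finally, we find the optimal order of the recoverable values of Feige and Reichman: a randomized polynomial time algorithm recovers $\Omega(\log^2 d(v)/d(v))$ from every vertex $v$ of every independent set, for all degrees simultaneously.
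\end{abstract}

\section{Introduction}

Independent sets are very hard to approximate in general graphs, so performance guarantees are usually stated in terms of some measure of sparsity. The classical measures are maximum degree, degeneracy and average degree. Feige and Reichman~\cite{FR} studied a finer guarantee. An algorithm has {\em recoverable values} $\rho_0\ge\rho_1\ge\cdots$ if its output has expected size at least $\sum_{v\in I}\rho_{d(v)}$ for every independent set $I$, where $d(v)$ is the degree of $v$. Their main algorithms pass to a random subgraph of small degeneracy and small average degree, and then call an approximation algorithm for such graphs. They asked how large recoverable values can be, and whether vertex weights make a difference.

Behind these questions is a more basic one: what is the best approximation ratio for each measure of sparsity? For constant maximum degree $d$ the answer is known to be $d/\log^2d$, up to powers of $\log\log d$. For the two measures on which~\cite{FR} relies, a gap of more than $\log d$ has remained. One might expect the answer to be $d/\log^2d$ for them as well. We show that three different answers occur.

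Our notation is as follows. MIS and MWIS are the problems of finding an independent set of maximum size and of maximum weight, and $\alpha(G)$ is the optimal value. A graph is {\em $d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors. We take $d\ge3$. Approximation ratios are written as numbers larger than~1, and for randomized algorithms they refer to the expected value of the output. The letters $c$ and $C$ denote positive absolute constants, not always the same.

\subsection{Our results}

Our main result concerns MWIS in $d$-degenerate graphs. Such a graph is $(d+1)$-colorable, so a $1/(d+1)$ fraction of the total weight is always available. We show that under the Small Set Expansion Hypothesis (SSEH) it is hard to beat this by more than a constant factor, even when some independent set holds an $\Omega(1/\log d)$ fraction of the weight. We give a matching algorithm. We also determine the thresholds for the two unweighted problems.

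\begin{center}
\begin{tabular}{llll}
\hline
Problem & Threshold & Algorithm & Hardness\\
\hline
MWIS, degeneracy $d$ & $\Theta(d/\log d)$ & Theorem~\ref{thm:walg} & Theorem~\ref{thm:sse} (SSEH)\\
MIS, average degree $d$ & $\Theta(d/\log^{3/2}d)$ & Theorem~\ref{thm:ualg} & Theorem~\ref{thm:avghard}\\
MIS, degeneracy $d$ & $\Theta(d/\log^{2}d)$ & Theorem~\ref{thm:ualg} & known~\cite{AKS,BK}\\
\hline
\end{tabular}
\end{center}

The algorithms are randomized and run in polynomial time with no restriction on $d$. The lower bounds hold for every sufficiently large constant $d$. Those in the last two rows assume only $\mathrm{NP}\not\subseteq\mathrm{BPP}$.

We do not know how to remove SSEH from the first row. The separation between MIS and MWIS, however, does not need it. From unique games alone we obtain hardness $d(\log\log d)^{1-o(1)}/\log^2d$ for MWIS in $d$-degenerate graphs (Theorem~\ref{thm:ug}). By the recently announced proof of the Unique Games Conjecture~\cite{UGT}, this is an NP-hardness result.

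For recoverable values, \cite{FR} obtained $\rho_d=\min[1,\rho/(d+1)]$ with $\rho=7/3$, and with $\rho=\Omega(\log\delta/\log\log\delta)$ in graphs of minimum degree $\delta$. We obtain $\rho_d=\Omega(\log^2d/d)$ for MIS in every graph (Theorem~\ref{thm:rv}), and this order is best possible.

\subsection{Related work}

{\bf Greedy and LP.} For average degree $d$, Hochbaum~\cite{Hochbaum} obtained the ratio $(d+1)/2$, and Halld\'orsson and Radhakrishnan~\cite{HR} improved it to $(2d+3)/5$.

{\bf SDP.} Building on~\cite{KMS,AK}, Halld\'orsson~\cite{H} obtained $O(d\log\log d/\log d)$ for MIS with average degree $d$ and for MWIS with degeneracy $d$; see also Halperin~\cite{Halperin}. We know of no later asymptotic improvement for these two problems. For maximum degree $d$, Bansal, Gupta and Guruganesh~\cite{BGG} used an SDP hierarchy to obtain the ratio $\tilde O(d/\log^2d)$, in time exponential in $d$. They bounded the integrality gap of the basic SDP by $\tilde O(d/\log^{3/2}d)$. Here $\tilde O$ hides powers of $\log\log d$. All our algorithms use only the basic SDP.

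{\bf Hardness.} The best previous lower bound for every row of the table comes from graphs of bounded maximum degree. The following was proved by Austrin, Khot and Safra~\cite{AKS} under the Unique Games Conjecture, and unconditionally by Bhangale and Khot~\cite{BK}.

\begin{proposition}
\label{pro:aks}
For every sufficiently large $D$ it is NP-hard, under randomized reductions, to distinguish $n$-vertex graphs of maximum degree at most $D$ with $\alpha\ge cn/\ln D$ from those with $\alpha\le Cn\ln D/D$.
\end{proposition}

{\bf Entropy methods.} Shearer~\cite{Shearer} used entropy to show that clique-free graphs have large independent sets. The right order for a fixed excluded clique was recently obtained in~\cite{AEKS}, and a version that depends on individual degrees in~\cite{DDMNS}. Liu et al.~\cite{LMRRW} showed that a Markov chain can find large independent sets long before it mixes, because its distribution becomes locally stationary; see also~\cite{DT}.

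\subsection{Our techniques}

Proposition~\ref{pro:aks} is proved by sampling edges at random, and this leaves independent sets of density about $\ln d/d$. To reach $O(1/d)$ we need another way of making a graph sparse. We take many copies of a graph $H$, arrange them in layers, and join each copy completely to a small tuple of vertices from earlier layers. One chosen vertex in the tuple then blocks the whole copy. This operation is in the spirit of Zykov's construction~\cite{Zykov}, and layers of equal weight but very different sizes are familiar from work on fractional coloring~\cite{DOW}. With suitable tuples, it reduces soundness from $K/d$ to roughly $\sqrt K/d$. We iterate it $\log\log d$ times while losing only a constant factor in completeness overall.

The tuples come from a small set expansion instance. As in~\cite{RS,RST,Man}, we use randomly permuted and slightly noisy sequences of its vertices. The analysis needs a sharp lower tail estimate. We prove one directly, as an approximate form of Borell's reverse hypercontractive inequality~\cite{Borell,MORSS}.

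Our algorithms for MIS use simulated annealing, with a penalty for each edge inside the current set. Raising the penalty costs free energy, and raising the reward for a vertex regains it. The SDP vectors certify a favorable exchange rate between the two. The computation behind this resembles the Bochner-type identities of~\cite{BCDP}. It involves only two vertices at a time, so local stationarity as in~\cite{LMRRW} suffices, and no mixing is needed.

\section{An algorithm for MWIS}
\label{sec:MWIS}

The basic SDP for weights $w_v\ge0$ is:

\medskip
maximize $\sum_v w_vx_v$

subject to

$\|a_0\|=1$, and $\ip{a_0}{a_v}=\|a_v\|^2=x_v$ for every vertex $v$.

$\ip{a_u}{a_v}=0$ for every edge $(u,v)$.
\medskip

A feasible solution of value at least $\alpha(G)/2$ can be found in polynomial time. We ignore the routine issues of numerical precision, and we discard vertices with $x_v=0$. Let $z_v=a_v/x_v-a_0+e_v$, where the $e_v$ are orthonormal vectors in new dimensions. Then
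\begin{equation}
\label{eq:z}
\|z_v\|^2=1/x_v,\qquad \ip{z_u}{z_v}=-1\ \mbox{ for every edge }(u,v).
\end{equation}

The next algorithm is the Gaussian rounding of~\cite{KMS,Halperin} with a separate threshold for each vertex. Comparing Gaussian tails with each other, rather than estimating them separately, saves the factor $\log\log d$.

\begin{theorem}
\label{thm:walg}
MWIS in $d$-degenerate graphs can be approximated within $O(d/\log d)$.
\end{theorem}

\begin{proof}
Let $y_v=x_v\ln d$. The heaviest class of a $(d+1)$-coloring has weight at least $\sum_v w_v/(d+1)$. So we may assume that $d$ is large, and it suffices to produce an independent set that contains each $v$ with $y_v\ge1$ with probability at least $y_v/(4d)$. Consider only these vertices.

Let $\bar\Phi$ be the standard Gaussian upper tail, and define $t_v$ by $\bar\Phi(t_v)=y_v/(2d)$. Since $y_v\le\ln d$, we have $t_v\ge\sqrt{\ln d}$. Pick a standard Gaussian vector $\gamma$, and mark $v$ if $\ip{\gamma}{\sqrt{x_v}z_v}\ge t_v$. Output the marked vertices that have no earlier marked neighbor.

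For an edge $(u,v)$ the two Gaussians have correlation $-r$, where $r=\sqrt{x_ux_v}$. Also $rt_ut_v\ge\sqrt{y_uy_v}\ge\sqrt{y_u}$. Using $\bar\Phi(t+s)\le e^{-st}\bar\Phi(t)$ for $s,t\ge0$,
\[
\Pr[u\mbox{ marked}\mid v\mbox{ marked}]\le\bar\Phi(t_u+rt_v)\le\frac{y_ue^{-\sqrt{y_u}}}{2d}\le\frac1{2d}.
\]
Hence a marked vertex is output with probability at least $1/2$.
\end{proof}

\section{Algorithms for MIS}
\label{sec:MIS}

A {\em $k$-representation} of a graph consists of vectors $z_v$ with $\|z_v\|^2\le k$ and $\ip{z_u}{z_v}=-1$ on every edge. For $y>0$ define
\[
g(y)=\Bigl(\ln\frac1{1-e^{-y/5}}\Bigr)^{-1}.
\]
This function is increasing. It has order $1/\ln(1/y)$ as $y\to0$ and order $e^{y/5}$ as $y\to\infty$. Consequently
\begin{equation}
\label{eq:sums}
\sum_{j\in\mathbb Z}\frac{2^j}{g(2^j)}<\infty,\qquad\sum_{j\in\mathbb Z}\frac{2^j}{\sqrt{g(2^j)}}<\infty.
\end{equation}

\begin{lemma}
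\label{lem:anneal}
Suppose we are given $k\ge1$, $D\ge3$, an $n$-vertex graph that has a $k$-representation, and numbers $D_v\in[D,D^2]$ with $D_v\ge d(v)$. In time polynomial in $n$ and $D$ one can find an independent set of expected size at least
\[
c\,g\Bigl(\frac{\ln D}k\Bigr)\sum_v\frac{\ln D}{D_v}.
\]
\end{lemma}

\begin{proof}
Put $L=\ln D$, $W=\sum_v1/D_v$ and $\beta_0=1/g(L/k)$. The goal is $cLW/\beta_0$. The greedy algorithm finds $\sum_v1/(d(v)+1)\ge W/2$ vertices, so we may assume $\beta_0<L/100$. This implies $k\le D^2$. The definition of $g$ gives
\begin{equation}
\label{eq:beta}
\beta_0\ge D^{-1/5},\qquad\int_{\beta_0}^\infty\frac{k\,d\beta}{e^\beta-1}=k\ln\frac1{1-e^{-\beta_0}}=\frac L5.
\end{equation}

\noindent{\bf The algorithm.} Let $T$ be a sufficiently large polynomial in $n$ and $D$, and let $h=(2L-\beta_0)/T$. Set
\[
\beta_t=\beta_0+th,\qquad\lambda_0=D^{-1/4},\qquad\ln\lambda_{t+1}=\ln\lambda_t+\frac{hk}{e^{\beta_t}-1}.
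\]
By~(\ref{eq:beta}), $\ln\lambda_t\le-L/4+L/5+hk/\beta_0\le0$. Let $e(S)$ be the number of edges inside a vertex set $S$. Let $\pi_t$ be the distribution on all vertex sets with $\pi_t(S)\propto\lambda_t^{|S|}e^{-\beta_te(S)}$.

\begin{enumerate}
\item Put each vertex $v$ in $S$ independently with probability $p_v=L/(4\beta_0D_v)$. Note that $p_v\le D^{-1/2}$.
\item For $t=0,\ldots,T-1$, pick vertices $u,v$ independently and uniformly. Resample their membership in $S$ according to $\pi_t$, conditioned on the rest of $S$.
\item Delete one endpoint of every edge inside $S$.
\end{enumerate}

Let $\nu_t$ be the distribution of $S$ after $t$ steps. Writing $\Ent$ for Shannon entropy, define the free energy
\[
F_t(\nu)=\Ent(\nu)+\E_\nu\bigl[\,|S|\ln\lambda_t-\beta_te(S)\bigr].
\]
It equals a constant minus $\KL(\nu\|\pi_t)$. At the start,
\begin{equation}
\label{eq:start}
F_0(\nu_0)\ge\sum_vp_v\ln\frac{\lambda_0}{p_v}-\frac{\beta_0}2\sum_vD_vp_v^2\ge\frac L8\sum_vp_v=\frac{L^2W}{32\beta_0}\ge3W.
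\end{equation}
We show that the free energy hardly decreases.

\medskip
\noindent{\bf The exchange rate.} Fix $t$ and drop it from $\lambda_t,\beta_t,\pi_t$. Let $\sigma_v$ indicate $v\in S$, let $N(v)$ be the neighborhood of $v$, and put
\[
r_v=\lambda e^{-\beta|N(v)\cap S|}\le1,\qquad\xi_v=\sigma_v-r_v(1-\sigma_v).
\]
Under $\pi$, the variable $\xi_v$ has mean zero given $S\setminus\{v\}$. Define
\[
\Psi_{uv}=\begin{cases}
\xi_v^2-(1+r_v)\sigma_v&\mbox{if }u=v,\\
\xi_u\xi_v-(e^\beta-1)\sigma_u\sigma_v&\mbox{if }(u,v)\mbox{ is an edge},\\
\xi_u\xi_v&\mbox{otherwise}.
\end{cases}
\]
We claim that under $\pi$, $\Psi_{uv}$ has mean zero given $S\setminus\{u,v\}$. In the first case $\Psi_{vv}=-r_v\xi_v$. In the third case the two factors are conditionally independent. In the second case let $\theta=e^{-\beta}$, and let $a,b$ be the values of $r_u,r_v$ when $\sigma_u=\sigma_v=0$. The states $00,10,01,11$ have relative weights $1,a,b,ab\theta$, and on them $\xi_u\xi_v$ equals $ab,-b\theta,-a\theta,1$. The weighted sum is $ab(1-\theta)=(e^\beta-1)ab\theta$, which proves the claim.

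For every $S$, the $k$-representation gives
\[
0\le\Bigl\|\sum_v\xi_vz_v\Bigr\|^2\le2k|S|-2(e^\beta-1)e(S)+\sum_{u,v}\ip{z_u}{z_v}\Psi_{uv}.
\]
Equivalently,
\begin{equation}
\label{eq:exchange}
\Gamma_t(S):=\frac{k|S|}{e^\beta-1}-e(S)\ge-\frac1{2(e^\beta-1)}\sum_{u,v}\ip{z_u}{z_v}\Psi_{uv}.
\end{equation}

\noindent{\bf One step.} Let $\nu_t^{uv}$ be the result of resampling $u,v$ in $\nu_t$. Thus $\nu_{t+1}$ is the average of the $\nu_t^{uv}$. Let $\epsilon_t$ be the average of $\|\nu_t-\nu_t^{uv}\|_1$. The chain rule for relative entropy gives $F_t(\nu_t^{uv})-F_t(\nu_t)=\KL(\nu_t\|\nu_t^{uv})$. By Pinsker's inequality and the concavity of $F_t$,
\[
F_t(\nu_{t+1})\ge F_t(\nu_t)+\epsilon_t^2/2.
\]
The function $\Psi_{uv}$ has mean zero under $\nu_t^{uv}$, and the average of $\|\nu_{t+1}-\nu_t^{uv}\|_1$ is at most $2\epsilon_t$. All terms on the right of~(\ref{eq:exchange}) are bounded by a polynomial in $D$. Hence $\E_{\nu_{t+1}}\Gamma_t\ge-B\epsilon_t$, where $B$ is a polynomial in $n$ and $D$ that does not depend on $T$. Therefore
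\[
F_{t+1}(\nu_{t+1})=F_t(\nu_{t+1})+h\E_{\nu_{t+1}}\Gamma_t\ge F_t(\nu_t)+\frac{\epsilon_t^2}2-hB\epsilon_t\ge F_t(\nu_t)-\frac{h^2B^2}2.
\]
The total loss is at most $2L^2B^2/T$. We take $T$ large enough that this is at most $D^{-2}\le W$.

\medskip
\noindent{\bf The output.} Since $\sum_SD^{-2|S|}\le e^{n/D^2}\le e^W$, Gibbs' inequality gives $\Ent(\nu_T)\le2L\,\E|S|+W$. As $\lambda_T\le1$ and $\beta_T=2L$,
\[
2L\,\E_{\nu_T}\bigl[\,|S|-e(S)\bigr]\ge F_T(\nu_T)-W\ge F_0(\nu_0)-2W.
\]
By~(\ref{eq:start}) the output has expected size at least $LW/(192\beta_0)$.
\end{proof}

The lemma also applies to a graph of {\em average} degree at most $D$. Remove the vertices of degree above $2D$, which are at most half of all vertices, and take $D_v=2D$. The expected size obtained is at least
\begin{equation}
\label{eq:avg}
c\,g\Bigl(\frac{\ln D}k\Bigr)\frac{n\ln D}D.
\end{equation}

\begin{theorem}
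\label{thm:ualg}
MIS can be approximated within $O(d/\log^2d)$ in $d$-degenerate graphs, and within $O(d/\log^{3/2}d)$ in graphs of average degree at most $d$.
\end{theorem}

\begin{proof}
Solve the SDP, and for $j\in\mathbb Z$ let $V_j=\{v:2^j\le x_v\ln d<2^{j+1}\}$. Then
\begin{equation}
\label{eq:classes}
\alpha(G)\le\frac4{\ln d}\sum_j2^j|V_j|.
\end{equation}
By~(\ref{eq:z}), each nonempty $G[V_j]$ has a $k$-representation with $k=2^{-j}\ln d\ge1$. Apply~(\ref{eq:avg}) to each of these graphs, run the greedy algorithm on $G$, and return the largest set found. Let $\ALG$ be its expected size.

If $G$ is $d$-degenerate, use $D=2d$. This gives $\ALG\ge c\,g(2^j)|V_j|\ln d/d$ for every $j$. Substituting in~(\ref{eq:classes}) and using the first sum in~(\ref{eq:sums}), we get $\alpha(G)\le C\,\ALG\cdot d/\ln^2d$.

If $G$ has $n$ vertices and average degree at most $d$, use $D=dn/|V_j|\ge d$. This gives $\ALG\ge c\,g(2^j)|V_j|^2\ln d/(dn)$. The greedy algorithm gives $\ALG\ge n/(d+1)$. The geometric mean of the two bounds is
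\[
\ALG\ge c\sqrt{g(2^j)\ln d}\;|V_j|/d.
\]
Now~(\ref{eq:classes}) and the second sum in~(\ref{eq:sums}) give $\alpha(G)\le C\,\ALG\cdot d/\ln^{3/2}d$.
\end{proof}

The exponent $3/2$ is the right one, as a padding argument shows.

\begin{theorem}
\label{thm:avghard}
For every sufficiently large $d$, approximating MIS within $cd/\ln^{3/2}d$ in graphs of average degree at most $d$ is NP-hard under randomized reductions.
\end{theorem}

\begin{proof}
Take a graph on $n\ge d$ vertices from Proposition~\ref{pro:aks}, with $D=\lfloor d\sqrt{\ln d}\rfloor$. Add disjoint cliques of size $\lfloor d/2\rfloor$, with between $2n\sqrt{\ln d}$ and $3n\sqrt{\ln d}$ vertices in total. The average degree becomes at most $d/2+d/2$. In the {\em yes} case $\alpha=\Omega(n/\ln d)$. In the {\em no} case the original graph and the cliques each contribute $O(n\sqrt{\ln d}/d)$.
\end{proof}

\section{Optimal recoverable values for MIS}

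For a vertex set $U$ of $G$, write $\rho(U)=\sum_{v\in U}\ln^2(d(v)+3)/(d(v)+3)$, with degrees taken in $G$.

\begin{theorem}
\label{thm:rv}
There is a randomized polynomial time algorithm that in every graph finds an independent set of expected size at least $c\max_I\rho(I)$, where $I$ ranges over the independent sets.
\end{theorem}

\begin{proof}
Fix $I$. Let $D_v=d(v)+3$, and for $i\ge0$ let $\Delta_i=3^{2^i}$ and $W_i=\{v:\Delta_i\le D_v<\Delta_i^2\}$.

First consider a set $U\subseteq W_i$. Solve the SDP on $G[U]$ with weights $1/D_v$, and let $V_j=\{v\in U:2^j\le x_v\ln\Delta_i<2^{j+1}\}$. Apply Lemma~\ref{lem:anneal} with $D=\Delta_i$ to each $G[V_j]$, and let $J(U)$ be the largest set found. Then $\E|J(U)|\ge c\,g(2^j)\ln\Delta_i\sum_{v\in V_j}1/D_v$ for every $j$. By~(\ref{eq:sums}),
\[
\rho(I\cap U)\le8\ln^2\Delta_i\sum_{v\in U}\frac{x_v}{D_v}\le16\ln\Delta_i\sum_j2^j\sum_{v\in V_j}\frac1{D_v}\le C\,\E|J(U)|.
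\]

Now fix a parity, and go over the indices $i$ of this parity in increasing order. Let $U_i$ consist of the vertices of $W_i$ with no neighbor chosen so far, and choose $J(U_i)$. The union $J$ of the chosen sets is independent. A chosen vertex of $W_i$ has fewer than $\Delta_i^2$ neighbors. A neighbor $u$ in a class processed later has $D_u\ge\Delta_i^4$, and so $\rho(\{u\})\le C/\sqrt{D_u}\le C/\Delta_i^2$. Summing over the indices of our parity,
\[
\sum_i\rho(I\cap W_i)\le\E\Bigl[\sum_i\rho(I\cap U_i)+C|J|\Bigr]\le C'\,\E|J|.
\]
Return the better result of the two parities.
\end{proof}

Recoverable values $\rho_0\ge\rho_1\ge\cdots$ give the approximation ratio $1/\rho_d$ for maximum degree $d$. Hence Proposition~\ref{pro:aks} forces $\rho_d=O(\log^2d/d)$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$, and Theorem~\ref{thm:rv} is optimal up to its constant.

\section{Hardness of MWIS in degenerate graphs}
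\label{sec:sse}

Consider a regular edge-weighted graph on a set $Z$. Give $Z$ the uniform probability measure, and let $P$ be the operator of one random walk step. SSEH~\cite{RS} asserts that for every $\eta>0$ there is $\delta>0$ for which it is NP-hard to distinguish the following cases.

{\em Yes}: some $A\subseteq Z$ of measure $\delta$ has $\ip{1_A}{P1_A}\ge(1-\eta)\delta$.

{\em No}: every $A\subseteq Z$ of measure $\delta$ has $\ip{1_A}{P1_A}\le\eta\delta$.

\noindent Here $\delta|Z|$ is an integer, which we may take to be at least~2. A random $A$ then has $\E\ip{1_A}{P1_A}\ge\delta^2/2$, so we may assume $\delta\le2\eta$.

\begin{theorem}
\label{thm:sse}
Assume SSEH. For every sufficiently large $d$, given a $d$-degenerate graph of total weight~1, it is NP-hard to distinguish between $\alpha\ge c/\ln d$ and $\alpha\le C/d$.
\end{theorem}

From here on $d$ is fixed and large, and $L=\lceil\ln d\rceil$. The notation $o(\cdot)$ refers to $\eta\to0$ with $d$ fixed. It is uniform over all instances and all functions considered.

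\subsection{The layering operation}

Let $(X,\mu)$ be a finite probability space with full support. An {\em $X$-graph} is a weighted graph of total weight~1 in which every vertex has a {\em type} in $X$, and the vertices of type $x$ have total weight $\mu(x)$. Random vertices are drawn according to weight. The {\em profile} of a vertex set $I$ is the function $f(x)=\Pr[v\in I\mid v\mbox{ has type }x]$. Its mean is the weight of $I$. For $Y\subseteq X$, let $\alpha_Y$ be the maximum weight of an independent set whose types all lie in $Y$.

A {\em $D$-test} is a distribution on tuples $(x_1,\ldots,x_D)\in X^D$. It {\em avoids} $Y$ if no $x_j$ lies in $Y$. For $f:X\to[0,1]$ let
\[
\miss(f)=\E\prod_{j=1}^D(1-f(x_j)).
\]

\begin{lemma}
\label{lem:layer}
Fix $D$ and $T$. Given a $d_0$-degenerate $X$-graph $H$ and a $D$-test, one can construct in polynomial time a $(d_0+D)$-degenerate $X$-graph $H'$ with the following properties.
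\begin{enumerate}
\item If the test avoids $Y$ with probability $a$, then $\alpha_Y(H')\ge a\,\alpha_Y(H)$.
\item Let $b,\epsilon>0$. Suppose that $\miss(f)\le\epsilon$ whenever $f$ is a convex combination of profiles of independent sets of $H$ and $\E f\ge b$. Then $\alpha(H')\le b+(\epsilon+1/T)\alpha(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph $H'$ has $T$ layers, each of weight $1/T$. The first layer is a copy of $H$. To build a later layer, define a random tuple $S=(v_1,\ldots,v_D)$ as follows. Draw $(x_1,\ldots,x_D)$ from the test. Then independently draw each $v_j$ from the union of the earlier layers, conditioned on having type $x_j$. For each possible $S$, the new layer contains a copy $H_S$ of $H$, with the same types and with weights multiplied by $\Pr[S]/T$. Join every vertex of $H_S$ to every vertex of $S$.

Ordering the vertices layer by layer shows that $H'$ is $(d_0+D)$-degenerate. A layer takes the number of vertices from $n$ to at most $n+n^D|V(H)|$, so the size is polynomial.

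For the first property, take a set attaining $\alpha_Y(H)$. Use it in the first layer, and in every $H_S$ for which $S$ has no type in $Y$. Such an $S$ contains no chosen vertex, so the union is independent.

For the second property, let $I$ be an independent set of weight more than $b$. Consider the shortest initial segment of layers in which $I$ has weight at least $b$. Its weight there is at most $b+\alpha(H)/T$. Fix a subsequent layer, and let $f$ be the profile of $I$ in the union of the layers before it, rescaled to total weight~1. Then $\E f\ge b$. All copies of $H$ have the same distribution of types, so $f$ is a convex combination of profiles of independent sets of $H$. Hence $\Pr[S\cap I=\emptyset]=\miss(f)\le\epsilon$. The set $I$ can meet $H_S$ only if it is disjoint from $S$. So this layer contributes at most $\epsilon\,\alpha(H)/T$.
\end{proof}

\subsection{A test from small set expansion}

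Let $N=\lceil1/(\delta L)\rceil$ and $N'=\lceil1/(\delta d)\rceil$, and let $X=Z^{N+N'}$ with the uniform measure. For $4\le m\le d$ and $1\le D\le d$, the test $\mathcal T(m,D)$ is the following.

\begin{enumerate}
\item Choose a {\em pool}: an $N\times m$ array of independent uniform points of $Z$.
\item Given the pool, generate $x_1,\ldots,x_D$ independently. For each of them, pick a uniform entry from every row and take one random walk step from it. Append $N'$ fresh uniform points, and permute all $N+N'$ points at random.
\end{enumerate}

\begin{lemma}
\label{lem:yes}
In the {\em yes} case there is $Y\subseteq X$ with $\mu(Y)\ge1/(2L)$ that every test $\mathcal T(m,D)$ avoids with probability at least $e^{-m/L-D/d}-o(1)$.
\end{lemma}

\begin{proof}
Let $Y$ consist of the sequences that contain a point of $A$. Then $\mu(Y)\ge1-e^{-1/L}\ge1/(2L)$. The test avoids $Y$ if the pool and the fresh points lie outside $A$, and no walk step enters $A$ from outside. Each step starts at a uniform point, so it enters $A$ from outside with probability at most $\eta\delta$. The probability of avoiding $Y$ is thus at least $(1-\delta)^{Nm+N'D}-ND\eta\delta$.
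\end{proof}

The {\em no} case is used only through the next lemma.

\begin{lemma}
\label{lem:third}
In the {\em no} case, every $\psi:Z\to[-1,1]$ with $\E\psi^2\le d\delta$ satisfies $\E|P\psi|^3=o(\delta)$.
\end{lemma}

\begin{proof}
We may assume $\psi\ge0$. Fix $s>0$, and let $B=\{P\psi>s\}$ and $B'=\{\psi>s/2\}$. Both sets have measure at most $M\delta$, where $M=4d/s^2$. Split each into at most $3M+1$ parts of measure at most $\delta/2$. Any two parts lie in a common set of measure $\delta$, so $\ip{1_B}{P1_{B'}}\le(3M+1)^2\eta\delta$. On $B$ we have $P1_{B'}\ge s/2$. Hence
\[
\E(P\psi)^3\le s\,\E(P\psi)^2+\Pr[B]\le sd\delta+\frac2s(3M+1)^2\eta\delta.
\]
Take $s=\eta^{1/6}$.
\end{proof}

\begin{lemma}
\label{lem:no}
Let $p=1-2/m$. In the {\em no} case, the test $\mathcal T(m,D)$ satisfies, for every nonzero $f:X\to[0,1]$,
\[
\miss(f)\le\frac{1+o(1)}{D\,(\E f)^{1/p}}.
\]
\end{lemma}

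\begin{proof}
Averaging $f$ over permutations of the coordinates changes neither side, so assume that $f$ is symmetric. Let $f_0:Z^N\to[0,1]$ be its average over the last $N'$ coordinates, and let $h=P^{\otimes N}f_0+1/D$. For $\phi:Z\to\mathbb R$ define $M\phi:Z^m\to\mathbb R$ by $M\phi(a_1,\ldots,a_m)=\frac1m\sum_j\phi(a_j)$. Given the pool, the mean of $f(x_j)$ is $M^{\otimes N}h-1/D$. Write $\|\phi\|_r=(\E\phi^r)^{1/r}$, also for $r<1$. Since $(1-s)^D\le1/(1+Ds)$ for $s\in[0,1]$,
\[
\miss(f)\le\frac1{D\,\|M^{\otimes N}h\|_{-1}}.
\]
Since $s^p\ge s$ on $[0,1]$, we have $\|h\|_p\ge(\E f)^{1/p}$. So it suffices to prove
\begin{equation}
\label{eq:reverse}
\|M^{\otimes N}h\|_{-1}\ge(1-o(1))\|h\|_p.
\end{equation}

\noindent{\bf Restrictions to one variable.} Call $\phi:Z\to[1/D,2]$ {\em tame} if $\phi-\E\phi=P\psi$ for some $\psi$ as in Lemma~\ref{lem:third}. The tame functions form a convex set. We claim that every restriction of $h$ to one variable is tame.

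Fix $N-1$ of the first $N$ arguments of $f$. What remains is a symmetric function of $N'+1$ variables with variance at most~1. Its centered conditional expectations on single variables are its projections to mutually orthogonal subspaces, and they have equal norms. So each has variance at most $1/N'\le d\delta$. Thus every restriction of $f_0$ to one variable has variance at most $d\delta$. A restriction of $h$ is obtained by applying $P$ to an average of such restrictions and adding $1/D$. The claim follows.

\medskip
\noindent{\bf The inequality in one variable.} Write a tame function as $\phi=(1+u)\E\phi$, and let $\sigma^2=\E u^2$. Then $\E u=0$, $\sigma^2\le d^3\delta$, and $1/(2D)\le1+u\le2D$. By Lemma~\ref{lem:third} and convexity, $\E|Mu|^3\le\E|u|^3=o(\delta)$. Taylor's theorem gives
\[
\E(1+Mu)^{-1}=1+\frac{\sigma^2}m+o(\delta),\qquad\E(1+u)^p=1-\frac{p(1-p)}2\sigma^2+o(\delta).
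\]
We have $(1-p)/2=1/m$ and $\sigma^4=o(\delta)$. So both $\ln\|M\phi\|_{-1}$ and $\ln\|\phi\|_p$ equal $\ln\E\phi-\sigma^2/m+o(\delta)$. Hence there is $\kappa=e^{-o(\delta)}$ such that $\|M\phi\|_{-1}\ge\kappa\|\phi\|_p$ for all tame $\phi$.

\medskip
\noindent{\bf Tensorization.} We show by induction on $n$ that $\|M^{\otimes n}h\|_{-1}\ge\kappa^n\|h\|_p$ for every function $h$ on $Z^n$ whose restrictions to one variable are tame. For $z\in Z$ and $\omega\in(Z^m)^{n-1}$, let $G(z,\omega)=(M^{\otimes(n-1)}h(z,\cdot))(\omega)$. For each $\omega$, the function $G(\cdot,\omega)$ is tame by convexity. Therefore
\[
\|M^{\otimes n}h\|_{-1}\ge\kappa\bigl\|\,\|G\|_{p,z}\bigr\|_{-1,\omega}\ge\kappa\bigl\|\,\|G\|_{-1,\omega}\bigr\|_{p,z}\ge\kappa^n\|h\|_p,
\]
where the second subscript names the variable of integration. The last inequality is the inductive hypothesis. The middle one, raised to the power $p$, reads $\|\E_zG^p\|_{-1/p,\omega}\ge\E_z\|G^p\|_{-1/p,\omega}$. This is the reverse Minkowski inequality. Finally $\kappa^N=1-o(1)$, because $N\delta\le2$. This proves~(\ref{eq:reverse}).
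\end{proof}

\subsection{Proof of Theorem~\ref{thm:sse}}

Let $r=\lceil\log_2L\rceil$, and for $1\le i\le r$ let
\[
m_i=\lceil L/i^2\rceil,\qquad D_i=\lfloor d/2^i\rfloor.
\]
For large $d$ we have $m_i\ge4$, $\sum_im_i\le2L$, $D_i\ge d/2^{i+1}$ and $\sum_iD_i\le d$. Let $H_{r+1}$ be the edgeless graph on $X$. For $i=r,\ldots,1$, obtain $H_i$ from $H_{i+1}$ by Lemma~\ref{lem:layer}, with the test $\mathcal T(m_i,D_i)$ and $T=d$. The reduction outputs $H_1$, which is $d$-degenerate. We take $\eta$ to be a sufficiently small constant depending on $d$, so the reduction runs in polynomial time.

In the {\em yes} case, Lemmas~\ref{lem:layer} and~\ref{lem:yes} give
\[
\alpha(H_1)\ge\frac1{2L}\prod_{i=1}^r\bigl(e^{-m_i/L-D_i/d}-o(1)\bigr)\ge\frac{e^{-3}-o(1)}{2L}.
\]

In the {\em no} case, define $K_{r+1}=d$ and $K_i=3e^{4i^2}\sqrt{K_{i+1}}$. We show that $\alpha(H_i)\le K_i/d$, which is trivial for $i=r+1$. At step $i$ we have $1/p-1\le4/m_i\le4i^2/L$. So for $\E f\ge b\ge1/d$ we have $(\E f)^{1/p}\ge e^{-4i^2}b$, and Lemma~\ref{lem:no} gives
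\[
\miss(f)\le\frac{2^{i+2}e^{4i^2}}{db}\le\frac{e^{8i^2}}{db}.
\]
Take $b=e^{4i^2}\sqrt{K_{i+1}}/d$. By Lemma~\ref{lem:layer},
\[
\alpha(H_i)\le b+\frac{e^{8i^2}}{db}\cdot\frac{K_{i+1}}d+\frac1d\le3b=\frac{K_i}d.
\]
Unrolling the recursion,
\[
\ln K_1=2^{-r}\ln d+\sum_{i=1}^r2^{1-i}(4i^2+\ln3),
\]
which is bounded by an absolute constant.\hfill$\blacksquare$

\section{Separating MWIS from MIS without SSEH}

A {\em unique game} with $R$ labels is a distribution on constraints $(s,u,\pi)$. Here $s$ is a left vertex, $u$ is a right vertex, and $\pi$ is a permutation of $[R]$. A labeling $\ell$ satisfies the constraint if $\pi(\ell(u))=\ell(s)$. Khot's conjecture~\cite{Khot}, whose proof is announced in~\cite{UGT}, states that for every $\eta>0$ there is $R$ for which it is NP-hard to distinguish games of value at least $1-\eta$ ({\em yes}) from games of value at most $\eta$ ({\em no}).

\begin{theorem}
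\label{thm:ug}
For every sufficiently large $d$, it is unique games hard to approximate MWIS in $d$-degenerate graphs within
\[
c\,\frac d{\ln^2d}\cdot\frac{\ln\ln d}{\ln\ln\ln d}.
\]
\end{theorem}

We use the following known fact. It combines Theorem~1.14 and Proposition~1.15 of~\cite{Mossel} with the Gaussian form of the isoperimetric bound of~\cite{MORSS}. The influence of a coordinate is the expected variance in that coordinate when all others are fixed.

\begin{proposition}
\label{pro:mossel}
Fix a distribution on $\{0,1\}^2$ whose two bits are nonconstant and have correlation of absolute value $\varrho<1$. Let $(x,y)$ be a pair of strings whose coordinates are independent samples from it. For every $\epsilon>0$ there is $\tau>0$ such that the following holds. If $f,f'$ take values in $[0,1]$, all influences of $f$ are at most $\tau$, $\E f(x)=e^{-a^2/2}$ and $\E f'(y)=e^{-a'^2/2}$ with $a,a'\ge0$, then
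\[
\E[f(x)f'(y)]\ge\exp\Bigl(-\frac{a^2+2\varrho aa'+a'^2}{2(1-\varrho^2)}\Bigr)-\epsilon.
\]
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{thm:ug}.}
We build a layered version of the graph of~\cite{AKS}, and then apply Lemma~\ref{lem:layer} once. Let $q=1/L$ and $D=\lfloor d/2\rfloor$.

\medskip
\noindent{\bf Types.} A random type is a pair $(u,x)$, where $u$ is the right vertex of a random constraint and $x\in\{0,1\}^R$ has independent bits of mean $q$. To {\em query $x$ at $s$}, pick a random constraint $(s,u,\pi)$ at $s$, form $(u,x\circ\pi)$, and resample each bit with probability $1/d$ from the distribution of mean $q$. For $f:X\to[0,1]$, let $f_s(x)$ be the expected value of $f$ on this query, and let $m_s=\E f_s$. Thus $\E_sm_s=\E f$.

In the {\em no} case, for every $f$, all influences of $f_s$ are at most $\tau=\eta^{1/4}$, except for an $o(1)$ fraction of the vertices $s$. This is the usual decoding argument. After the resampling, the influences of $f(u,\cdot)$ sum to at most $d$. Label $u$ by a random coordinate of influence at least $\tau/2$, if there is one, and label $s$ by the most influential coordinate of $f_s$. By convexity of influences, this satisfies in expectation at least a $\tau^2/(4d)$ fraction of the constraints at each exceptional $s$. So the exceptional fraction is at most $4d\sqrt\eta$.

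In the {\em yes} case, fix a labeling $\ell$ of value at least $1-\eta$, and let $Y=\{(u,x):x_{\ell(u)}=1\}$. It has measure $q$.

\medskip
\noindent{\bf The graph $H$.} Choose $s$, and choose strings $x,x'$ whose coordinate pairs are independent, have means $q$, and never equal $(1,1)$. Query both strings at $s$, independently. This gives a symmetric distribution on pairs of types. Let $Q$ be its Markov operator.

The graph $H$ has $T=d^3$ layers. The vertices of layer $j$ are the outcomes of the following experiment, each weighted by its probability divided by $T$. Draw a type for the new vertex. Then repeat $D$ times independently: pick $i\in[T]$ uniformly, and if $i<j$, take a $Q$-step from the type of the new vertex and pick a random vertex of the resulting type in layer $i$. Join the new vertex to the vertices picked. This is a $D$-degenerate $X$-graph of polynomial size.

In the {\em yes} case $\ip{1_Y}{Q1_Y}\le2\eta+2q^2/d$. Take the vertices with type in $Y$ that have no earlier neighbor with type in $Y$. This shows $\alpha_Y(H)\ge q-D(2\eta+2q^2/d)\ge q/2$.

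In the {\em no} case, consider an independent set with profile $f$, and with profile $f^{(j)}$ within layer $j$. Let $F_j=\frac1T\sum_{i<j}f^{(i)}$. Independence gives $f^{(j)}\le e^{-D\,QF_j}$ pointwise, and hence $f^{(j)}\,QF_j\le\frac{3L}Df^{(j)}+d^{-3}$. Therefore
\[
\ip f{Qf}\le\frac2T\sum_j\ip{f^{(j)}}{QF_j}+\frac1T\le\frac{6L}D\,\E f+3d^{-3}.
\]
On the other hand, Proposition~\ref{pro:mossel} with $\varrho=q/(1-q)$ gives
\[
\ip f{Qf}\ge\E_sm_s^{2/(1-\varrho)}-o(1)\ge c\,(\E_sm_s^2-d^{-4})-o(1),
\]
because $m^{2/(1-\varrho)}\ge cm^2$ for $m\ge d^{-2}$. So $\E_sm_s^2\le C(\frac Ld\E f+d^{-3})$. This inequality is preserved by convex combinations. Thus there is an absolute constant $C_1\ge1$ such that every convex combination $f$ of profiles of independent sets with $\E f\ge1/d$ satisfies
\begin{equation}
\label{eq:second}
\E_sm_s^2\le C_1\frac Ld\,\E f.
\end{equation}
In particular $\alpha(H)\le C_1L/d$.

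\medskip
\noindent{\bf The test.} Let $t=\lfloor\ln L/(2C_2)\rfloor$, where $C_2$ is a large absolute constant. The test consists of $t$ independent groups of $\lfloor D/t\rfloor$ queries. For each group choose $s$, and choose $y\in\{0,1\}^R$ with independent bits of mean $1/t$. For each query of the group, independently form $x$ by keeping each~1 of $y$ with probability $tq$, and query $x$ at $s$. Apply Lemma~\ref{lem:layer} to $H$ and this test, with $d$ layers. The resulting graph $H'$ is $d$-degenerate.

In the {\em yes} case the test avoids $Y$ with probability at least $(1-1/t)^t-D(\eta+q/d)\ge1/5$. Hence $\alpha(H')\ge1/(10L)$.

In the {\em no} case let $\theta=20C_1\ln t/t$ and $b=\theta L/d$. Let $f$ be a convex combination of profiles of independent sets of $H$ with $\E f\ge b$. Call $s$ {\em good} if $m_s\ge b/2$ and all influences of $f_s$ are at most $\tau$. By~(\ref{eq:second}) and the Paley--Zygmund inequality, $s$ is good with probability at least $\theta/(4C_1)-o(1)\ge\theta/(5C_1)$.

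Fix a good $s$, and let $B$ be the set of $y$ with $\E[f_s(x)\mid y]\le m_se^{-C_2t}$. We claim that $\Pr[B]<1/2$. Otherwise apply Proposition~\ref{pro:mossel} to $f_s$ and $1_B$. Here $\varrho^2\le t/L\le1/4$, $a^2\le2L$ and $a'^2\le2$. It gives $\E[f_s(x)1_B(y)]\ge m_se^{-Ct}-o(1)$, with $C$ independent of $C_2$. For $C_2>C$ this contradicts the definition of $B$.

For $y\notin B$, the queries of a group are conditionally independent, and the expectations of $f$ on them sum to at least $\lfloor D/t\rfloor\,(b/2)\,L^{-1/2}\ge1$. So the product of the terms $1-f$ over this group has conditional expectation at most $1/2$. It follows that
\[
\miss(f)\le\Bigl(1-\frac\theta{20C_1}\Bigr)^t\le\frac1t.
\]
Lemma~\ref{lem:layer} gives $\alpha(H')\le b+(1/t+1/d)C_1L/d\le CL\ln t/(dt)$. The ratio between the two cases is at least $c\,dt/(L^2\ln t)$.\hfill$\blacksquare$

\section{Discussion}

We have determined the approximability of independent sets for degeneracy and for average degree, up to constant factors. In each case the basic SDP attains the threshold. The main question left open is whether Theorem~\ref{thm:sse} holds without SSEH. In a reduction from unique games, an independent set may confine itself to a small part of the game and escape the test. This is why Theorem~\ref{thm:ug} gains only about the number of places in the game that its test visits.

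The layers in our hard instances have very different sizes, so vertex weights vary enormously. By Theorem~\ref{thm:ualg}, hardness beyond $d/\log^2d$ does require weights that are not within a constant factor of each other. The instances also have unbounded maximum degree. They show that calling an algorithm for weighted degenerate graphs as a black box, as is done in~\cite{FR}, gives recoverable values of order $\log d/d$ at best, under SSEH. They do not rule out a weighted version of Theorem~\ref{thm:rv} by other means. Our results are asymptotic in the degree, and they do not determine the best constant $\rho$ of~\cite{FR}.

\end{document}
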